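\documentclass[reqno]{amsart}
\usepackage{amsmath,amsfonts,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cT}{\mathcal T}
\newcommand{\cO}{\mathcal O}
\newcommand{\cE}{\mathcal E}
\newcommand{\bj}{\mathbf j}
\newcommand{\one}{\mathbf 1}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\av}[1]{\langle #1\rangle}

\begin{document}

\title[The spherically symmetric Einstein--Euler equations]
{Global entropy solutions to the spherically symmetric Einstein--Euler
equations for large data away from the centre\vspace*{2ex}\\
{\footnotesize Generalized invariant regions in null coordinates and a
modified Lax--Friedrichs scheme}}
\author{Claude}
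\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider a self-gravitating relativistic fluid with pressure $p=k^2\rho$,
$0<k<1$, in spherical symmetry. Such a fluid forms shocks, so its collapse has to
be described by weak solutions. These have been constructed locally in time, for
data of bounded variation.

We construct entropy solutions in the large. The fluid data may be arbitrary
bounded functions and may contain vacuum. The geometric data satisfy the usual
condition excluding anti-trapped spheres, and the centre of symmetry is not part
of the data. Within the domain of dependence, the solution can end only where the
area radius tends to zero, and there the spheres are trapped and the curvature
blows up. In particular, the shell-crossing singularities of dust do not occur. If
the data are asymptotically flat and a trapped sphere is present, future null
infinity is complete. This is weak cosmic censorship for these solutions.

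The main difficulty is the pointwise estimate of the fluid, because gravity
produces source terms which are exponential in the Riemann invariants. We use
Tsuge's idea of an invariant region whose bounds are functions of position. Here
the bounds are primitives in the two null coordinates, and the Einstein equations
control their size. A difference scheme on a null lattice preserves this region
exactly.
\end{abstract}

\maketitle

\section{Introduction}
A perfect fluid moving in its own gravitational field obeys the Einstein--Euler
equations
\begin{equation}
\mathrm{Ric}-\tfrac12\,\mathrm{Scal}\;g=T,\qquad
T=(\rho+p)V\otimes V+p\,g,\qquad \operatorname{div}T=0 .
\label{eqn:EE}
\end{equation}
Here $g$ is a Lorentzian metric, $\rho\geq0$ is the energy density, $V$ is the unit
velocity and $p$ is the pressure. We take $p=\kappa\rho$ with $\kappa=k^2$, where
the sound speed $k\in(0,1)$ is a constant. Radiation corresponds to $\kappa=1/3$.

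In spherical symmetry we use null coordinates $u=t-x$, $v=t+x$ and write
\[
g=-\Omega^2du\,dv+r^2g_{S^2},\qquad
V=\Omega^{-1}(e^{-\phi}\partial_u+e^{\phi}\partial_v).
\]
Thus $r$ is the area radius and $\tanh\phi$ is the velocity. We put
\[
R=r^2,\quad \psi=\log(r\Omega^2),\quad \sigma=r^2\Omega^2\rho,\quad
\Theta=\psi-\frac{1+3\kappa}{2(1-\kappa)}\log R,
\]
\[
F=\begin{pmatrix}F_1\\F_2\end{pmatrix}
=\begin{pmatrix}(1-\kappa)\sigma\\(1+\kappa)\sigma e^{-2\phi}\end{pmatrix},\qquad
G=\begin{pmatrix}G_1\\G_2\end{pmatrix}
=\begin{pmatrix}(1+\kappa)\sigma e^{2\phi}\\(1-\kappa)\sigma\end{pmatrix}.
\]
Then $4r^2T_{uu}=G_1$, $4r^2T_{vv}=F_2$ and $4r^2T_{uv}=F_1=G_2$. The standard
double null form of \eqref{eqn:EE} (see \cite{Da,Ko}) consists of the wave equations
\begin{equation}
R_{uv}=f_R:=-\frac{\Omega^2}2+\frac{1-\kappa}4\sigma,\qquad
\psi_{uv}=f_\psi:=\frac{2\Omega^2-(1+3\kappa)\sigma}{8R},
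\label{eqn:wave}
\end{equation}
the Raychaudhuri equations
\begin{equation}
R_{uu}-\psi_uR_u=-\tfrac14G_1,\qquad R_{vv}-\psi_vR_v=-\tfrac14F_2,
\label{eqn:Ray}
\end{equation}
and the Euler equations
\begin{equation}
F_u+G_v=(1-\kappa)\sigma\begin{pmatrix}\Theta_u\\ \Theta_v\end{pmatrix}.
\label{eqn:Euler}
\end{equation}
The Hawking mass $m$ is defined by $1-2m/r=-4r_ur_v/\Omega^2$. A sphere is
\emph{trapped} if $r_u<0$ and $r_v<0$. The lines $u=\mathrm{const}$ and
$v=\mathrm{const}$ are called outgoing and ingoing rays.

We prescribe data on an open interval $I\subset\mathbf R$, bounded or not:
\begin{equation}
(r,r_t,\Omega,\Omega_t,\rho,\phi)|_{t=0}
=(r_0,r_1,\Omega_0,\Omega_1,\rho_0,\phi_0).
\label{eqn:data}
\end{equation}
We always suppose that $r_0,\Omega_0>0$, $r_0\in W^{2,\infty}_\loc$,
$r_1,\Omega_0\in W^{1,\infty}_\loc$, $\Omega_1\in L^\infty_\loc$, and that the
constraint equations hold at $t=0$:
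\begin{equation}
\begin{split}
(R_u)_x+\psi_uR_u+\tfrac12\Omega^2&=\tfrac14(F_1+G_1),\\
-(R_v)_x+\psi_vR_v+\tfrac12\Omega^2&=\tfrac14(F_2+G_2).
\end{split}
\label{eqn:constraint}
\end{equation}

In astrophysics, \eqref{eqn:EE} is the basic model of stellar collapse and of
accretion onto a black hole. The weak cosmic censorship conjecture asserts that the
resulting singularities are generically hidden from distant observers. In the
formulation of Christodoulou \cite{Ch2}, future null infinity should be complete.
For dust, that is $p=0$, shells of matter can cross and produce visible
singularities at positive radius \cite{YSM}. One expects a pressure $p=\kappa\rho$
to prevent this. Classical solutions cannot decide the question, because they stop
at the first shock.

Mathematically, \eqref{eqn:Euler} is a system of balance laws whose source is
generated by the solution. We recall what is known about it. In flat space, Smoller
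and Temple \cite{ST} obtained global planar solutions for large data of bounded
variation. Vacuum was treated by LeFloch and Yamazaki \cite{LY} and, for other
pressure laws, by Chen and Schrecker \cite{CS}. LeFloch and Xiang \cite{LX} studied
a fluid on a fixed Schwarzschild background.

For the coupled problem in spherical symmetry, the closest works are those of Groah
and Temple \cite{GT} and of Burtscher and LeFloch \cite{BL}. Both construct
solutions of bounded variation locally in time by the Glimm method, and \cite{BL}
exhibits data from which trapped spheres form. Global results with shocks concern
cosmological spacetimes with toroidal symmetry; see \cite{LR,GL}, and \cite{LL} for
the use of compensated compactness there. Christodoulou \cite{Ch1} studied a
two-phase fluid whose sound speeds are $0$ and $1$.

For matter which does not form shocks, much more is known. \emph{Extension
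principles} exclude first singularities at positive radius for collisionless matter
\cite{RRS,DR} and for charged scalar fields \cite{Ko}. Dafermos \cite{Da} showed
that such a principle, together with one trapped sphere, implies the completeness of
null infinity. To our knowledge, no corresponding theorem was available for a fluid
with shocks, for any $k\in(0,1)$.

We therefore have three aims.
\begin{itemize}
\item[(M1)] To continue solutions with large data through all shocks, for as long
as $r$ stays positive.
\item[(M2)] To admit bounded data with vacuum, such as a shell of fluid surrounded
by empty space.
\item[(M3)] To construct the whole exterior of a black hole which accretes an
arbitrary amount of fluid, and to prove that its null infinity is complete.
\end{itemize}

The following constants are used throughout:
\[
a_\pm=\frac{(1\pm k)^2}{4k},\qquad a=a_++a_-=\frac{1+\kappa}{2k},\qquad
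\omega=a_+a_-.
\]
Note that $a_+-a_-=1$.

\begin{definition}
The Riemann invariants are
\[
w=\frac{\log\sigma}{2a}+\phi,\qquad z=\frac{\log\sigma}{2a}-\phi .
\]
We call $U=(w,z)$ the state of the fluid.
\end{definition}

\begin{remark}\label{rem:state}
We have
\begin{equation}
\sigma=e^{a(w+z)},\qquad \sigma e^{\pm2\phi}=e^{2a_\pm w+2a_\mp z}.
\label{eqn:monomial}
\end{equation}
Hence upper bounds of $w$ and $z$ bound $F$ and $G$. We regard a state with
$w,z\leq M$ as the point $(e^w,e^z)$ of the compact square $S_M=[0,e^M]^2$. The
\emph{vacuum} is the subset $e^we^z=0$. Both $F$ and $G$ are continuous on $S_M$
and vanish on the vacuum. Where $\rho=0$ we put $e^w=e^z=0$.
\end{remark}

Let $\cT=\{t\geq0,\ x\pm t\in I\}$ be the domain of dependence of $I$. For
$P=(u,v)\in\cT$, let $J(P)=\{(u',v'):u'\leq u,\ v'\leq v,\ u'+v'\geq0\}$ be its
causal past. This triangle has the \emph{base} $[-u,v]\subset I$. A
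\emph{development domain} is a relatively open set $\cQ\subset\cT$ which contains
$\{t=0\}\cap\cT$ and satisfies $J(P)\subset\cQ$ for all $P\in\cQ$. We denote by
$R^f,\psi^f$ the solutions of the free wave equation with the Cauchy data of
$R,\psi$. They are locally Lipschitz on $\cT$.

\begin{definition}
An \emph{entropy solution} of \eqref{eqn:EE}, \eqref{eqn:data} on a development
domain $\cQ$ consists of positive locally Lipschitz functions $r,\Omega$ and
measurable functions $\rho\geq0$, $\phi$, with $e^w,e^z\in L^\infty_\loc(\cQ)$,
having the following properties. The equations \eqref{eqn:Ray} hold in the sense of
distributions. For $P\in\cQ$,
\begin{equation}
R(P)=R^f(P)+\iint_{J(P)}f_R\,du\,dv,\qquad
\psi(P)=\psi^f(P)+\iint_{J(P)}f_\psi\,du\,dv.
\label{eqn:dAlembert}
\end{equation}
For all $\theta\in C^1_0(\cQ)$,
\begin{equation}
\iint_\cQ\Big\{F\theta_u+G\theta_v
+(1-\kappa)\sigma\begin{pmatrix}\Theta_u\\ \Theta_v\end{pmatrix}\theta\Big\}du\,dv
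+\int_I(F+G)\theta\big|_{t=0}\,dx=0 .
\label{eqn:weak}
\end{equation}
Finally, $\operatorname{div}(\rho^{1/(1+\kappa)}V)\geq0$. This means that, with
$s=r^2\Omega\rho^{1/(1+\kappa)}$ and for $\theta\geq0$,
\begin{equation}
\iint_\cQ s\,(e^{-\phi}\theta_u+e^{\phi}\theta_v)\,du\,dv
+\int_I2s\cosh\phi\;\theta\big|_{t=0}\,dx\leq0 .
\label{eqn:entropy}
\end{equation}
\end{definition}

We make one geometric assumption. There is $x_0\in[\inf I,\sup I]$ such that, at
$t=0$ and for $x\in I$,
\begin{equation}
r_u<0\ \text{ if }x\geq x_0,\qquad r_v<0\ \text{ if }x\leq x_0 .
\label{eqn:admissible}
\end{equation}
For $x_0=\inf I$ this is the usual absence of anti-trapped spheres \cite{Da,Ko}.
An interior point $x_0$ allows data with two ends.

Our first theorem achieves (M1) and (M2).

\begin{theorem}\label{thm:main}
Let $0<k<1$. Suppose that the data satisfy \eqref{eqn:admissible} and
\begin{equation}
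\rho_0\geq0,\qquad \rho_0^{\,k/(1+\kappa)}e^{|\phi_0|}\in L^\infty_\loc(I).
\label{eqn:IC}
\end{equation}
Then there is an entropy solution on a development domain $\cQ$ with the following
properties.
\begin{itemize}
\item[(i)] $r\in C^{1,1}_\loc(\cQ)$. On $J(P)$, the functions $w,z,|\psi|$ are
bounded above by a constant which depends only on $k$, on the data in a
neighbourhood of the base of $J(P)$, and on a positive lower bound for the single
value $r(P)$.
\item[(ii)] If $P\in\cQ$ tends to a point of $\cT\setminus\cQ$, then $r(P)\to0$.
Moreover, the sphere $P$ is eventually trapped, and the sectional curvature
$2m/r^3$ of $g$ along its tangent planes tends to $+\infty$.
\end{itemize}
\end{theorem}

For (M3), let $\sup I=\infty$ and let $x_1\in I$, $x_1\geq x_0$. We need only a weak
form of asymptotic flatness: at $t=0$,
\begin{equation}
\lim_{x\to\infty}r_0=\infty,\qquad \sup_{x\geq x_1}|m|<\infty,\qquad
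\int_{x_1}^\infty r_v\,dx=\infty .
\label{eqn:AF}
\end{equation}
The \emph{exterior region} $\cO$ is the union of those outgoing rays with
$u\leq-x_1$ which lie in $\cQ$ for all $v\geq-u$ and along which $r\to\infty$.

\begin{theorem}\label{thm:WCC}
In the situation of Theorem \ref{thm:main}, assume \eqref{eqn:AF}. Suppose that
$r_v\leq0$ at some point of $\cQ$ on the ray $u=-x_1$; for instance, suppose that
the initial sphere $x_1$ is trapped. Then $\cO$ is not empty, and its closure is
contained in $\cQ$.

Furthermore, future null infinity is complete. That is, if the ray $u=u_0$ lies in
$\cO$, then the ingoing null geodesic with initial vector $\partial_u$ at $(u_0,v)$
stays in $\cO$ for an affine length which tends to $\infty$ as $v\to\infty$.
\end{theorem}

The vector $\partial_u$ is parallel along $u=u_0$, so this is the normalization of
\cite{Ch2,Da}.

\begin{remark}
The fluid data can be chosen freely. Let $\rho_0\geq0$ and $\phi_0$ be any bounded
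functions on $I=(1,\infty)$ with $\int x^2\rho_0\,dx<\infty$. Put $r_0=x$,
$\Omega_0=1$ and $r_1=-\sqrt{2m/x}$, so that $r_u<0$. Eliminating $\psi_t$ from
\eqref{eqn:constraint} leaves the ordinary differential equation
\[
4m_x=(F_1+G_1)r_v-(F_2+G_2)r_u .
\]
Take any $m(1)>1/2$. Since $m_x\geq0$ where $2m\leq x$, and
$|m_x|\leq Cx^2\rho_0(1+\sqrt m)$, the solution is global, bounded and at least
$1/2$. The first equation of \eqref{eqn:constraint} then determines $\Omega_1$. The
spheres near $x=1$ are trapped, and both theorems apply.
\end{remark}

\begin{remark}
We do not prove uniqueness. We also say nothing about the causal future of a regular
centre: for data on $\mathbf R^3$, the theorems are applied with $I=(0,\infty)$. At
the centre, naked singularities do form from smooth data when $\kappa$ is small
\cite{GHJ}.
\end{remark}

\subsection{Outline of the proof}
We first explain the main estimate for a smooth solution with $\rho>0$. The diagonal
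form of \eqref{eqn:Euler} is
\begin{equation}
\begin{split}
(1-k)e^{-\phi}\Big(w_u-\frac{a_+}a\Theta_u\Big)
+(1+k)e^{\phi}\Big(w_v+\frac{a_-}a\Theta_v\Big)&=0,\\
(1+k)e^{-\phi}\Big(z_u+\frac{a_-}a\Theta_u\Big)
+(1-k)e^{\phi}\Big(z_v-\frac{a_+}a\Theta_v\Big)&=0.
\end{split}
\label{eqn:diagonal}
\end{equation}
If $\Theta$ is constant, $\{w,z\leq M\}$ is an invariant region in the sense of
Chueh, Conley and Smoller \cite{CCS}. One might try to absorb the source by letting
$M$ depend on $t$. However, $\nabla\Theta$ is an integral of $\sigma$ along light
rays, and $\sigma$ may be as large as $e^{2aM}$. This leads to $M''=Ce^{2aM}$, which
blows up in finite time.

For nozzle flow, Tsuge \cite{T1} introduced \emph{generalized invariant regions}.
Their bounds contain the primitive of an integrable function $b(x)$ which dominates
the coefficient of the source. The derivative of the bound along a characteristic
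then compensates the source, and only $\int b$ enters the estimate. In later work
\cite{T2}, the bounds also contain integrals of the solution. We apply this idea in
each null coordinate. Suppose that
\[
|\Theta_u|\leq b(u),\qquad|\Theta_v|\leq\tilde b(v)\qquad\text{on }J(P).
\]
Both $u$ and $v$ increase along sound characteristics, and $a_\pm<a$. Hence
\eqref{eqn:diagonal} shows that
\begin{equation}
\Big\{(w,z):\ w,z\leq M+\int^ub(u')\,du'+\int^v\tilde b(v')\,dv'\Big\}
\label{eqn:region}
\end{equation}
is invariant.

If $R$ and $1/R$ are bounded on $J(P)$, then by \eqref{eqn:wave} we may take
$b(u)=C+C\int(\Omega^2+\sigma)\,dv$, and likewise $\tilde b$. We have no pointwise
control of $b$, but \eqref{eqn:region} requires only a bound for
$\iint(\Omega^2+\sigma)\,du\,dv$. The equations \eqref{eqn:Ray} and
\eqref{eqn:admissible} bound $\iint\Omega^2$. Since $\kappa<1$, the wave equation for
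$R$ then bounds $\iint\sigma$. This way of bounding $\iint T_{uv}$ is taken from the
extension principles of \cite{DR,Ko}. The new point is that \eqref{eqn:region}
converts it into a pointwise bound for a fluid with shocks.

As in \cite{T1}, we justify the argument with a scheme adapted to the region. We
make $\Theta$ constant in each cell of a null lattice. A state which crosses an edge
is translated in the $(w,z)$-plane according to \eqref{eqn:diagonal}, and the two
states which enter a cell are merged conservatively.

Section 2 collects facts on entropies and on the geometry of solutions. Section 3
defines the scheme, and Section 4 proves the discrete form of \eqref{eqn:region}.
Theorems \ref{thm:main} and \ref{thm:WCC} are proved in Sections 5 and 6. Appendix A
reduces the Young measures in the presence of vacuum.

\section{Preliminary}

\subsection{Entropy pairs}
For $\alpha>0$ put $\beta=\omega/\alpha$ and
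\begin{equation}
\begin{split}
\eta_\alpha&=(1-k)(\alpha+a_+)\,e^{(\alpha+a_-)w+(\beta+a_+)z},\\
q_\alpha&=(1+k)(\alpha+a_-)\,e^{(\alpha+a_+)w+(\beta+a_-)z}.
\end{split}
\label{eqn:pairs}
\end{equation}
These are relativistic counterparts of the exponential entropies which Huang and
Wang \cite{HW} used for isothermal gas. They are continuous on $S_M$ and vanish on
the vacuum. By \eqref{eqn:monomial}, $\eta_\alpha$ is a positive multiple of
$F_2^{A}F_1^{B}$, and $q_\alpha$ is a positive multiple of $G_1^{A'}G_2^{B'}$, where
\begin{align*}
A&=-\frac{(\alpha-a_+)(\alpha+a_-)}{2\alpha},&
B&=\frac{a_+(\alpha^2-a_-^2)}{a\alpha},\\
A'&=\frac{(\alpha+a_+)(\alpha-a_-)}{2\alpha},&
B'&=-\frac{a_-(\alpha^2-a_+^2)}{a\alpha}.
\end{align*}
These exponents satisfy
\[
A+B=A'+B'=1+\frac{(\alpha-a_+)(\alpha-a_-)}{2a\alpha}.
\]

\begin{lemma}\label{lem:entropy}
Regard $\eta_\alpha$ as a function of $F\in(0,\infty)^2$ and $q_\alpha$ as a
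function of $G\in(0,\infty)^2$. Then $\nabla_F\eta_\alpha=\nabla_Gq_\alpha$ at every
state $U\in\mathbf R^2$. Both Hessians are positive definite if
$\alpha\notin[a_-,a_+]$, and negative definite if $\alpha\in(a_-,a_+)$.
\end{lemma}

\begin{proof}
The first claim reads $B\eta_\alpha/F_1=A'q_\alpha/G_1$ and
$A\eta_\alpha/F_2=B'q_\alpha/G_2$. It follows on substituting
\[
\frac{q_\alpha}{\eta_\alpha}
=\frac{(1+k)(\alpha+a_-)}{(1-k)(\alpha+a_+)}e^{2\phi},\qquad
\frac{a_\pm}a=\frac{(1\pm k)^2}{2(1+\kappa)}.
\]
The Hessian determinant of $X^AY^B$ has the sign of $AB(1-A-B)$, and its first
diagonal entry has the sign of $A(A-1)$. If $\alpha\notin[a_-,a_+]$, then $AB<0$ and
$A+B>1$. If $\alpha\in(a_-,a_+)$, then $A,B>0$ and $A+B<1$. The same holds for
$A',B'$.
\end{proof}

\subsection{Merging of two states}
The next lemma takes the place of the Riemann solution. Its entropy inequality is
the usual one for flux vector splittings \cite{Bo}.

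\begin{lemma}\label{lem:merge}
For $U',U''\in\mathbf R^2$ there is a unique $U\in\mathbf R^2$ such that
\begin{equation}
F(U)+G(U)=F(U')+G(U'').
\label{eqn:merge}
\end{equation}
It satisfies
\begin{equation}
w\leq\max\{w',w''\},\qquad z\leq\max\{z',z''\}.
\label{eqn:max}
\end{equation}
Let $\alpha\neq a_\pm$, $(\eta,q)=(\eta_\alpha,q_\alpha)$ and
$D=\eta(U')+q(U'')-\eta(U)-q(U)$. Then $D\geq0$ if $\alpha\notin[a_-,a_+]$, and
$D\leq0$ otherwise. If $w,z\leq M$, then
\begin{equation}
|\eta(U')-\eta(U)|+|q(U'')-q(U)|\leq C_{\alpha,M}\big(|D|+|D|^{1/2}\big).
\label{eqn:jump}
\end{equation}
\end{lemma}

\begin{proof}
The vector $F+G$ is proportional to $\sigma$, and the ratio of its components
increases from $0$ to $\infty$ with $\phi$. So $F+G$ is a bijection from
$\mathbf R^2$ onto $(0,\infty)^2$, and $U$ is well defined.

Let $\Lambda$ be the common gradient at $U$ given by Lemma \ref{lem:entropy}. By
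\eqref{eqn:merge}, $D=D'+D''$, where
\begin{align*}
D'&=\eta(U')-\eta(U)-\Lambda\cdot(F(U')-F(U)),\\
D''&=q(U'')-q(U)-\Lambda\cdot(G(U'')-G(U)).
\end{align*}
By convexity or concavity, both terms have the asserted sign. In particular,
$\eta_\alpha(U)\leq\eta_\alpha(U')+q_\alpha(U'')$ for $\alpha\notin[a_-,a_+]$. Raise
this to the power $1/\alpha$ and let $\alpha\to\infty$. We obtain the first
inequality of \eqref{eqn:max}. The power $1/\beta$ and the limit $\alpha\to0$ give
the second.

Finally, write $F_2(U')/F_2(U)=1+\zeta_1$ and $F_1(U')/F_1(U)=1+\zeta_2$. Then
\[
D'=\eta(U)H(\zeta),\qquad H(\zeta)=(1+\zeta_1)^A(1+\zeta_2)^B-1-A\zeta_1-B\zeta_2 .
\]
The function $|H|$ is convex and has a nondegenerate minimum $0$ at $\zeta=0$. Hence
$|H|\geq c\min\{|\zeta|^2,|\zeta|\}$. Since
$\eta(U')-\eta(U)=\eta(U)(H+A\zeta_1+B\zeta_2)$, we get
\[
|\eta(U')-\eta(U)|\leq C|D'|+C\big(\eta(U)|D'|\big)^{1/2}.
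\]
The same argument applies to $q$. As $|D'|,|D''|\leq|D|$, \eqref{eqn:jump} follows.
\end{proof}

\subsection{Geometry of solutions}
Our scheme approximates only \eqref{eqn:wave} and \eqref{eqn:Euler}. The remaining
equations are recovered as follows.

\begin{lemma}\label{lem:constraint}
Let $R>0$ and $\psi$ be locally Lipschitz on a development domain $\cQ$, let
$e^w,e^z\in L^\infty_\loc(\cQ)$, and let \eqref{eqn:dAlembert} and \eqref{eqn:weak}
hold. Then \eqref{eqn:Ray} holds and $r\in C^{1,1}_\loc(\cQ)$.
\end{lemma}

\begin{proof}
Since $\partial_u=\partial_v-\partial_x$, we have
\[
Z:=R_{uu}-\psi_uR_u+\tfrac14G_1
=-(R_u)_x-\psi_uR_u-\tfrac12\Omega^2+\tfrac14(F_1+G_1).
\]
By \eqref{eqn:dAlembert}, $R_u=R^f_u(u)+\int_{-u}^vf_R(u,v')\,dv'$, and similarly for
$\psi_u$. So these locally bounded functions are Lipschitz in $v$, and continuous in
$t$ with values in $L^1_\loc$. By \eqref{eqn:weak}, $F+G$ is weakly continuous in $t$
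and attains its initial value. Thus $Z$ is continuous in $t$ with values in
distributions in $x$, and $Z|_{t=0}=0$ by \eqref{eqn:constraint}.

Using $(\Omega^2)_u=\Omega^2(\psi_u-R_u/(2R))$, we compute
\begin{align*}
Z_v&=(f_R)_u-f_\psi R_u-\psi_uf_R+\tfrac14(G_1)_v\\
&=\tfrac14\big\{(F_1)_u+(G_1)_v-(1-\kappa)\sigma\Theta_u\big\}=0.
\end{align*}
Therefore $Z=0$. The second equation of \eqref{eqn:Ray} is symmetric. All second
derivatives of $R$ are now locally bounded.
\end{proof}

We may rewrite \eqref{eqn:Ray} as
\begin{equation}
\Big(\frac{r_u}{\Omega^2}\Big)_u=-\frac{G_1}{8r\Omega^2}\leq0,\qquad
\Big(\frac{r_v}{\Omega^2}\Big)_v=-\frac{F_2}{8r\Omega^2}\leq0 .
\label{eqn:monotone}
\end{equation}
The functions $r_u,r_v,\Omega,m$ are locally Lipschitz. Hence differential
inequalities between them which hold almost everywhere can be integrated along every
ray.

\begin{lemma}\label{lem:geometry}
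In the situation of Lemma \ref{lem:constraint}, assume \eqref{eqn:admissible}. Let
$I'\subset I$ be a compact interval, and let $r_-$ and $r_+$ be the minimum and the
maximum of $r_0$ on $I'$. If $P\in\cQ$ and the base of $J(P)$ lies in $I'$, then
\[
\min\{r(P),r_-\}\leq r\leq r_+\ \text{ on }J(P),\qquad
\iint_{J(P)}\Omega^2\,du\,dv\leq C,
\]
where $C$ depends only on the data on $I'$. If $r(P)<r_-$, then $P$ is trapped.
\end{lemma}

\begin{proof}
By \eqref{eqn:admissible} and \eqref{eqn:monotone}, there is $c>0$, depending only
on the data on $I'$, such that in $J(P)$
\[
c\,\Omega^2\leq-r_u\ \text{ if }v\geq x_0,\qquad
c\,\Omega^2\leq-r_v\ \text{ if }-u\leq x_0 .
\]
Since $-u\leq v$, every point falls under one of these cases. Integration along the
corresponding ray gives $r\leq r_+$ and $\iint\Omega^2\leq2|I'|r_+/c$.

By \eqref{eqn:monotone}, the minimum of $r$ on a segment of a ray is attained at an
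end point. Apply this first to the ingoing ray which ends at $P$, and then to the
outgoing rays which end on that ray. This gives the lower bound. Finally, if
$r_u(P)\geq0$ or $r_v(P)\geq0$, then $r$ is nondecreasing along the corresponding ray
up to $P$, and so $r(P)\geq r_-$.
\end{proof}

\section{Construction of Approximate Solutions}
Let $h\in(0,1)$ be the mesh length. We use the lattice points $(u,v)=(ih,jh)$ with
$i+j\geq0$ for which $[-(i+1)h,(j+1)h]\subset I$. On a compact subset of $\cT$, the
last condition is automatic for small $h$. We call $i+j$ the \emph{level}, and we
define $R_{ij}$, $\psi_{ij}$ and $U_{ij}$ by induction on it. The other quantities,
such as $\Omega^2_{ij}$, $\Theta_{ij}$ and $\sigma_{ij}$, are computed from these as
in Section 1.

The point $(-jh,jh)$ of level $0$ has $x=jh$. There $R$ and $\psi$ take their initial
values. With $w_0,z_0$ the Riemann invariants of the data, we put
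\[
e^{w_{-j,j}}=h+\frac1h\int_{(j-1/2)h}^{(j+1/2)h}e^{w_0}dx,\qquad
e^{z_{-j,j}}=h+\frac1h\int_{(j-1/2)h}^{(j+1/2)h}e^{z_0}dx .
\]
By \eqref{eqn:IC}, these values are locally bounded uniformly in $h$. As step
functions of $x$, they converge almost everywhere to $e^{w_0}$ and $e^{z_0}$.

Now let $i+j\geq1$, and suppose that the scheme is defined at all other lattice
points of $J(ih,jh)$.

\medskip
\noindent{\it Step 1.} We discretize \eqref{eqn:dAlembert}:
\begin{equation}
R_{ij}=R^f(ih,jh)+h^2\sum(f_R)_{i'j'},\qquad
\psi_{ij}=\psi^f(ih,jh)+h^2\sum(f_\psi)_{i'j'}.
\label{eqn:scheme-metric}
\end{equation}
The sums run over $i'<i$, $j'<j$, $i'+j'\geq0$. If $R_{ij}\leq0$, the scheme is left
undefined at this point and in its future.

\medskip
\noindent{\it Step 2.} Put $\delta'_{ij}=\Theta_{ij}-\Theta_{i-1,j}$ and
$\delta''_{ij}=\Theta_{ij}-\Theta_{i,j-1}$. We translate the two preceding states:
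\begin{equation}
U'_{ij}=U_{i-1,j}+\frac{\delta'_{ij}}a\,(a_+,-a_-),\qquad
U''_{ij}=U_{i,j-1}+\frac{\delta''_{ij}}a\,(-a_-,a_+).
\label{eqn:translate}
\end{equation}
By \eqref{eqn:monomial}, the first translation multiplies $F_1$ by $e^{\delta'}$ and
preserves $F_2$. The second multiplies $G_2$ by $e^{\delta''}$ and preserves $G_1$.

\medskip
\noindent{\it Step 3.} We define $U_{ij}$ by merging $U'_{ij}$ and $U''_{ij}$ as in
Lemma \ref{lem:merge}.

\medskip
The construction gives the discrete balance law
\begin{equation}
F_{ij}-F_{i-1,j}+G_{ij}-G_{i,j-1}
=(1-\kappa)\begin{pmatrix}\sigma_{i-1,j}(e^{\delta'_{ij}}-1)\\
\sigma_{i,j-1}(e^{\delta''_{ij}}-1)\end{pmatrix}.
\label{eqn:discrete-Euler}
\end{equation}
For each pair \eqref{eqn:pairs} with $\alpha\ne a_\pm$, it also gives
\begin{equation}
\begin{split}
&\eta_{ij}-\eta_{i-1,j}+q_{ij}-q_{i,j-1}\\
&\qquad=(e^{B\delta'_{ij}}-1)\eta_{i-1,j}+(e^{B'\delta''_{ij}}-1)q_{i,j-1}-D_{ij},
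\end{split}
\label{eqn:discrete-entropy}
\end{equation}
where $D_{ij}$ is the quantity $D$ of Lemma \ref{lem:merge}.

The approximate solution $(R^h,\psi^h,U^h)$ equals $(R_{ij},\psi_{ij},U_{ij})$ in the
cell $[ih,(i+1)h)\times[jh,(j+1)h)$. These cells miss a part of the strip
$0\leq t<h/2$. There we use $R^f$, $\psi^f$ and the vacuum.

\section{$L^\infty$ Estimate of the Approximate Solutions}
For $P\in\cT$ we put
\[
N^h(P)=\max\Big\{\max R_{ij},\ \max R_{ij}^{-1},\ h^2\sum\Omega^2_{ij}\Big\},
\]
where the maxima and the sum are taken over the lattice points in $J(P)$. We put
$N^h(P)=\infty$ if the scheme is undefined at one of them, and $N^h(P)=0$ if there
are none. The function $N^h$ is nondecreasing in $u$ and $v$. It involves only the
metric, but we show that it controls the fluid.

In this section we fix a compact interval $I'\subset I$, take $h$ small, and consider
only triangles whose bases lie in $I'$. Let $M$ be an upper bound, independent of
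$h$, of $w$ and $z$ at the points of level $0$ in $I'$.

\begin{theorem}\label{thm:bound}
For each $N$ there is a constant $C$, depending only on $N$, $k$ and the data near
$I'$, with the following property. If $N^h(P)\leq N$, then
\begin{equation}
w_{ij}\leq C,\qquad z_{ij}\leq C,\qquad|\psi_{ij}|\leq C
\label{eqn:goal}
\end{equation}
at all lattice points of $J(P)$. Moreover, the values of $R$, $\psi$ and $\Theta$ at
neighbouring lattice points of $J(P)$ differ by at most $Ch$.
\end{theorem}

\begin{proof}
We may assume that $P=(i_0h,j_0h)$ is a lattice point. Let $\Delta$ be the set of
indices of the lattice points in $J(P)$, and let
$\Delta^\circ=\{(i,j)\in\Delta:i<i_0,\ j<j_0\}$.

\medskip
\noindent{\bf Estimate 1: the integral of the density.}
The first equation of \eqref{eqn:scheme-metric} at $P$ reads
\[
\frac{1-\kappa}4\,h^2\sum_{\Delta^\circ}\sigma_{ij}
=R_{i_0j_0}-R^f(P)+\frac{h^2}2\sum_{\Delta^\circ}\Omega^2_{ij}.
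\]
Hence $E_{ij}:=\Omega^2_{ij}+\sigma_{ij}$ satisfies
\begin{equation}
h^2\sum_{\Delta^\circ}E_{ij}\leq C .
\label{eqn:L1}
\end{equation}
Since $R\geq1/N$, we have $|f_R|+|f_\psi|\leq CE$ on $\Delta$. So
\eqref{eqn:scheme-metric} and \eqref{eqn:L1} give $|\psi_{ij}|\leq C$ on $\Delta$.

\medskip
\noindent{\bf Estimate 2: the functions $b$ and $\tilde b$.}
Let $(i,j)\in\Delta$ have positive level. By \eqref{eqn:scheme-metric},
\begin{equation}
R_{ij}-R_{i-1,j}=R^f(ih,jh)-R^f((i-1)h,jh)+h^2\sum_{1-i\leq j'<j}(f_R)_{i-1,j'}.
\label{eqn:difference}
\end{equation}
Analogous formulas hold for $\psi$ and for differences in $j$. Because $\log R$ is
Lipschitz on $[1/N,N]$, we obtain
\begin{equation}
|\delta'_{ij}|\leq hb_i,\qquad|\delta''_{ij}|\leq h\tilde b_j,
\label{eqn:b}
\end{equation}
where
\[
b_i=C+Ch\sum_{j':\,(i-1,j')\in\Delta^\circ}E_{i-1,j'},\qquad
\tilde b_j=C+Ch\sum_{i':\,(i',j-1)\in\Delta^\circ}E_{i',j-1}.
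\]
Here $b_i$ does not depend on $j$, and $\tilde b_j$ does not depend on $i$.

\medskip
\noindent{\bf Estimate 3: the invariant region.}
For $(i,j)\in\Delta$ put
\[
M_{ij}=M+h\sum_{-j_0<l\leq i}b_l+h\sum_{-i_0<l\leq j}\tilde b_l .
\]
We claim that
\begin{equation}
w_{ij}\leq M_{ij},\qquad z_{ij}\leq M_{ij}.
\label{eqn:discrete-region}
\end{equation}
This is true at level $0$. Suppose that it holds at $(i-1,j)$ and $(i,j-1)$. By
\eqref{eqn:translate}, \eqref{eqn:b} and $a_\pm<a$, both components of $U'_{ij}$ are
at most $M_{i-1,j}+hb_i=M_{ij}$. Both components of $U''_{ij}$ are at most
$M_{i,j-1}+h\tilde b_j=M_{ij}$. Now \eqref{eqn:max} yields
\eqref{eqn:discrete-region} at $(i,j)$.

By \eqref{eqn:L1} and $(i_0+j_0)h\leq|I'|$, we have $M_{ij}\leq C$. This proves
\eqref{eqn:goal}. It follows that $f_R$ and $f_\psi$ are bounded on $\Delta$, and
\eqref{eqn:difference} and its analogues give the last assertion.
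\end{proof}

The estimate allows us to enlarge a triangle by an amount independent of $h$. For
$P=(u,v)$ we write $P^\tau=(u+\tau,v+\tau)$.

\begin{lemma}\label{lem:extend}
Let $N\geq\max_{I'}\max\{r_0^2,r_0^{-2}\}$. There is $\tau_0>0$ such that the
following holds for $0<\tau,h\leq\tau_0$. If $P\in\cT$, $N^h(P)\leq N$, and the base
of $J(P^\tau)$ lies in $I'$, then $N^h(P^\tau)\leq N+1$.
\end{lemma}

\begin{proof}
It suffices to show that $N^h(Q)\leq N+1$ for every lattice point $Q\in J(P^\tau)$.
This is clear at level $0$. Suppose that it holds at all other lattice points of
$J(Q)$. Theorem \ref{thm:bound}, applied with $N+1$, bounds $f_R$ and $f_\psi$ at
those points. Hence Step 1 defines $R$ and $\psi$ at $Q$, we have $|\psi|\leq C$
there, and neighbouring values of $R$ in $J(Q)$ differ by at most $Ch$.

From any lattice point of $J(Q)$, at most $2\tau/h+2$ backward steps lead into $J(P)$
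or to level $0$. Therefore
\[
1/N-C(\tau+h)\leq R\leq N+C(\tau+h)\qquad\text{in }J(Q).
\]
For small $\tau_0$ this gives $1/(N+1)\leq R\leq N+1$. In particular, the scheme is
defined at $Q$ and $\Omega^2\leq C$ in $J(Q)$. The set $J(Q)\setminus J(P)$ contains
at most $C(\tau+h)h^{-2}$ lattice points. So
$h^2\sum_{J(Q)}\Omega^2_{ij}\leq N+C(\tau+h)\leq N+1$.
\end{proof}

\section{Convergence of the Approximate Solutions}
Choose a sequence $h\to0$ along which $N^h(P)$ has a limit in $[0,\infty]$ for every
$P\in\cT$ with rational coordinates. Let $\cQ$ be the union of the sets
\[
\{(u,v)\in\cT:\ u<u(P),\ v<v(P)\}
\]
over the rational points $P$ for which the limit is finite. Lemma \ref{lem:extend},
applied to points of the initial line, shows that $\cQ$ contains that line. Thus
$\cQ$ is a development domain.

The bounds of Theorem \ref{thm:bound} hold on each compact subset of $\cQ$ for small
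$h$. After passing to a subsequence, $R^h$ and $\psi^h$ converge locally uniformly in
$\cQ$ to locally Lipschitz functions $R>0$ and $\psi$. The step functions $\delta'/h$
and $\delta''/h$ are bounded difference quotients of $\Theta^h$. Hence they converge
weakly-$*$ in $L^\infty_\loc$ to $\Theta_u$ and $\Theta_v$.

\subsection{Compactness of the fluid}
We use two standard results \cite{Mu,Ta}; see also \cite{DaC}. Murat's lemma states
that a sequence which is bounded in $L^1_\loc$ and in $W^{-1,\infty}_\loc$ is
precompact in $H^{-1}_\loc$. The div--curl lemma states that, if two sequences of
planar vector fields converge weakly in $L^2_\loc$ and their divergences are
precompact in $H^{-1}_\loc$, then their determinant converges in the sense of
distributions to the determinant of the limits.

\begin{proposition}\label{pro:compact}
For $\alpha\neq a_\pm$, the sequence $\eta_\alpha(U^h)_u+q_\alpha(U^h)_v$ is
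precompact in $H^{-1}_\loc(\cQ\cap\{t>0\})$.
\end{proposition}

\begin{proof}
Fix $P\in\cQ$, and sum \eqref{eqn:discrete-entropy} over the points of positive level
in $J(P)$. The left side telescopes to $O(h^{-1})$ bounded terms. There are
$O(h^{-2})$ source terms, each of size $O(h)$. Since all $D_{ij}$ have the same sign,
\begin{equation}
\sum|D_{ij}|\leq C/h .
\label{eqn:dissipation}
\end{equation}
Put
\[
\bar\eta(u,v)=\frac1h\int_{u-h}^u\eta_\alpha(U^h(u',v))\,du',\qquad
\bar q(u,v)=\frac1h\int_{v-h}^vq_\alpha(U^h(u,v'))\,dv' .
\]
In a cell of positive level, $\bar\eta_u+\bar q_v$ is $h^{-1}$ times the left side of
\eqref{eqn:discrete-entropy}. By \eqref{eqn:dissipation}, it is bounded in $L^1$ on
compact subsets of the interior of $J(P)$. As $\bar\eta$ and $\bar q$ are bounded,
Murat's lemma shows that $\bar\eta_u+\bar q_v$ is precompact in $H^{-1}_\loc$ there.

In the cell $(i,j)$, \eqref{eqn:jump} gives
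\begin{align*}
|\bar\eta-\eta_\alpha(U^h)|+|\bar q-q_\alpha(U^h)|
&\leq|\eta_{ij}-\eta_{i-1,j}|+|q_{ij}-q_{i,j-1}|\\
&\leq C\big(h+|D_{ij}|+|D_{ij}|^{1/2}\big).
\end{align*}
By \eqref{eqn:dissipation} and the Cauchy--Schwarz inequality, the left side is
$O(h^{1/2})$ in $L^1$. It is bounded, so it tends to $0$ in $L^2$. This proves the
proposition.
\end{proof}

A further subsequence of $U^h$ generates Young measures $\nu_{u,v}$, which are
locally carried by one of the squares $S_M$. We write $\av{\cdot}$ for integration
with respect to $\nu_{u,v}$. By the div--curl lemma, for almost every $(u,v)$,
\begin{equation}
\av{\eta_\alpha q_{\alpha'}-\eta_{\alpha'}q_\alpha}
=\av{\eta_\alpha}\av{q_{\alpha'}}-\av{\eta_{\alpha'}}\av{q_\alpha}.
\label{eqn:Tartar}
\end{equation}
This holds first for a countable dense set of parameters, and then for all
$\alpha,\alpha'>0$ by continuity. In Appendix A we prove the following.

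\begin{proposition}\label{pro:Young}
Let $\nu$ be a probability measure on $S_M$ which satisfies \eqref{eqn:Tartar} for
all $\alpha,\alpha'>0$. Then either $\nu$ is concentrated on the vacuum, or it is a
Dirac mass.
\end{proposition}

Let $U(u,v)$ be the vacuum in the first case, and the point which carries
$\nu_{u,v}$ otherwise. Then $\Psi(U^h)\to\Psi(U)$ in $L^1_\loc(\cQ)$ for every
continuous function $\Psi$ of $(e^w,e^z)$ which vanishes on the vacuum. This applies
to $F$, $G$, $\eta_\alpha$ and $q_\alpha$.

\subsection{Proof of Theorem \ref{thm:main}}
We first verify the equations. Passing to the limit in \eqref{eqn:scheme-metric} gives
\eqref{eqn:dAlembert}. Next, multiply \eqref{eqn:discrete-Euler} by $h\theta_{ij}$,
where $\theta_{ij}=\theta(ih,jh)$, and sum over $i+j\geq1$. After summation by parts,
the left side is
\[
-h\sum_{i+j\geq1}\big\{F_{ij}(\theta_{i+1,j}-\theta_{ij})
+G_{ij}(\theta_{i,j+1}-\theta_{ij})\big\}
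-h\sum_{i+j=0}\big\{F_{ij}\theta_{i+1,j}+G_{ij}\theta_{i,j+1}\big\}.
\]
It converges to $-\iint(F\theta_u+G\theta_v)\,du\,dv-\int(F+G)\theta|_{t=0}\,dx$. On
the right side, $(e^{\delta'}-1)/h$ and $(e^{\delta''}-1)/h$ converge weakly-$*$ to
$\Theta_u$ and $\Theta_v$, while $\sigma^h$ and its translates by $h$ converge
strongly. We obtain \eqref{eqn:weak}. Lemma \ref{lem:constraint} then yields
\eqref{eqn:Ray} and $r\in C^{1,1}_\loc$.

For the entropy inequality take $\alpha=\sqrt\omega\in(a_-,a_+)$. Then
\[
(\eta,q)=\frac{1-\kappa}{2k}\,\sigma^{1/(1+\kappa)}(e^{-\phi},e^{\phi}),\qquad
B=B'=\frac{1-\kappa}{2(1+\kappa)},\qquad D_{ij}\leq0 .
\]
The same summation, applied to \eqref{eqn:discrete-entropy}, gives for $\theta\geq0$
\[
\iint\big\{\eta(\theta_u+B\Theta_u\theta)+q(\theta_v+B\Theta_v\theta)\big\}du\,dv
+\int(\eta+q)\theta\big|_{t=0}\,dx\leq0 .
\]
By approximation this holds for Lipschitz test functions, so we may replace $\theta$
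by $e^{-B\Theta}\theta$. Since $e^{-B\Theta}\sigma^{1/(1+\kappa)}=s$, we get
\eqref{eqn:entropy}. Thus the limit is an entropy solution on $\cQ$.

Now fix a compact interval $I'\subset I$ and $\varepsilon>0$. By Lemma
\ref{lem:geometry} and the uniform convergence of the metric, there is $N$, depending
only on $\varepsilon$ and the data on $I'$, such that
\begin{equation}
\limsup_{h\to0}N^h(P)<N
\label{eqn:N}
\end{equation}
whenever $P\in\cQ$, $r(P)\geq\varepsilon$ and the base of $J(P)$ lies in $I'$.
Theorem \ref{thm:bound} now gives (i).

To prove (ii), let $P_n\in\cQ$ converge to $P_*\in\cT$, and suppose that
$r(P_n)\geq\varepsilon$. Choose $I'$ so that its interior contains the base of
$J(P_*)$. By \eqref{eqn:N} and Lemma \ref{lem:extend}, there are $N$ and $\tau>0$,
independent of $n$, such that $\limsup_hN^h(P_n^\tau)\leq N+1$ for all large $n$. For
large $n$, the triangle $J(P_n^\tau)$ contains a rational point both of whose
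coordinates exceed those of $P_*$. By the definition of $\cQ$, we conclude that
$P_*\in\cQ$.

Consequently $r(P)\to0$ whenever $P\in\cQ$ tends to a point of $\cT\setminus\cQ$. By
Lemma \ref{lem:geometry}, such a sphere $P$ is eventually trapped. Then $2m>r$, and
so $2m/r^3>r^{-2}\to\infty$. \qed

\section{Completeness of Null Infinity}
We prove Theorem \ref{thm:WCC}. The argument follows Dafermos \cite{Da}, with Theorem
\ref{thm:main} (ii) as the extension principle. We give the details because our
solutions are not smooth.

From \eqref{eqn:wave} and \eqref{eqn:monotone} we have, almost everywhere,
\begin{equation}
4\Omega^2m_u=F_1r_u-G_1r_v,\qquad 4\Omega^2m_v=G_2r_v-F_2r_u .
\label{eqn:mass}
\end{equation}
We work in $\cQ_1=\cQ\cap\{u\leq-x_1\}$. There $v\geq x_0$, and so $r_u<0$. Hence
$r_v>0$ is equivalent to $2m<r$, and where this holds we have $m_u\leq0\leq m_v$. By
the hypothesis and \eqref{eqn:monotone}, $r$ is bounded on $\cQ\cap\{u=-x_1\}$. Choose
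$L$ such that $r<4L$ on this set and $|m|\leq L$ for $t=0$, $x\geq x_1$. Put
\[
\cE=\cQ_1\cap\{r>4L\}.
\]
This set is not empty, by \eqref{eqn:AF}.

\medskip
\noindent{\it Step 1. Estimates in $\cE$.}
The ingoing ray which ends at a point of $\cE$ lies in $\cE$, and $m\leq L$ at its
initial point. Along it, $m$ cannot increase while $2m<r$. Hence $m\leq L<r/4$
persists, and $r_v>0$ in $\cE$. By \eqref{eqn:monotone}, $r_v>0$ on the whole outgoing
ray which ends at a point of $\cE$. So $m$ is nondecreasing on that ray, and
$m\geq-L$ in $\cE$.

The wave equation for $R$ now gives, in $\cE$,
\[
r_{uv}=\frac{2m\,r_ur_v}{r(r-2m)}+\frac{F_1}{8r}\geq\frac{4L\,r_ur_v}{r^2}.
\]
Therefore
\begin{equation}
(\log r_v)_u\geq\frac{4Lr_u}{r^2},\qquad(\log(-r_u))_v\leq\frac{4Lr_v}{r^2}.
\label{eqn:far1}
\end{equation}
Also, by \eqref{eqn:monotone} and \eqref{eqn:mass},
\begin{equation}
\Big(\log\frac{-r_u}{\Omega^2}\Big)_u=\frac{G_1}{8r(-r_u)}
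\leq\frac{-2m_u}{r-2m}\leq-\frac{m_u}L .
\label{eqn:far2}
\end{equation}

\medskip
\noindent{\it Step 2. The exterior region.}
Along an outgoing ray which starts in $\cE$, the radius increases. By Theorem
\ref{thm:main} (ii), the ray never leaves $\cQ$. The first inequality of
\eqref{eqn:far1} gives $r_v(u,v)\geq e^{-1}r_v(-v,v)$ in $\cE$. So $r\to\infty$ along
the ray, by \eqref{eqn:AF}. Thus $\cE\subset\cO$.

On every ray of $\cO$ we have $r_v>0$, by \eqref{eqn:monotone}. Hence
$r\geq\inf_{x\geq x_1}r_0>0$ in $\cO$. By Theorem \ref{thm:main} (ii), the closure of
$\cO$ lies in $\cQ$.

\medskip
\noindent{\it Step 3. The affine length.}
Let the ray $u=u_0$ lie in $\cO$. For large $v$ it lies in $\cE$, and the second
inequality of \eqref{eqn:far1} gives $-r_u(u_0,v)\leq C$. The ingoing ray from
$(u_0,v)$ either reaches $u=-x_1$, where $r<4L$, or first leaves $\cQ$, in which case
$r\to0$. In both cases it stays in $\cE$ up to a point $(u_1,v)\in\cQ$ with $r=4L$.

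By \eqref{eqn:far2} and $|m|\leq L$, the function $-r_u/\Omega^2$ grows on this
segment at most by the factor $e^2$. The affine length of the segment is therefore
\[
\int_{u_0}^{u_1}\frac{\Omega^2(u,v)}{\Omega^2(u_0,v)}\,du
\geq e^{-2}\int_{u_0}^{u_1}\frac{r_u(u,v)}{r_u(u_0,v)}\,du
\geq\frac{r(u_0,v)-4L}{e^2C}.
\]
The right side tends to $\infty$ with $v$. \qed

\appendix
\section{Reduction of the Young measure near the vacuum}
We prove Proposition \ref{pro:Young}. Reduction theorems with vacuum are known for
isothermal gas \cite{HW,LS} and for relativistic fluids in flat space \cite{LY,CS}.
We give a short proof adapted to the family \eqref{eqn:pairs}. Like the method of
Lions, Perthame and Souganidis \cite{LPS}, it compares the regularity of the two sides
of the commutation relation.

The translation $(w,z)\mapsto(w-M,z-M)$ multiplies $\eta_\alpha$ and $q_\alpha$ by the
same constant, so we may take $M=0$. The vacuum does not contribute to
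\eqref{eqn:Tartar}. From now on, $\nu$ denotes the restriction of the measure to the
non-vacuum states $(w,z)\in(-\infty,0]^2$. We write $\wedge$ for the determinant of
two planar vectors.

\medskip
\noindent{\it Step 1. The entropy kernel.}
Define
\[
\chi(y,z)=\sum_{n\geq0}\frac{(\omega z)^n\,y^{n+1}}{n!\,(n+1)!},
\]
and, with $\chi$ and $\chi_y$ evaluated at $(w-\xi,z)$,
\[
\bj_\xi(w,z)=\Big((1-k)e^{a_-w+a_+z}(\chi_y+a_+\chi),\
(1+k)e^{a_+w+a_-z}(\chi_y+a_-\chi)\Big).
\]
The series shows that, for $l\geq0$ and every $\lambda>0$,
\begin{equation}
\begin{split}
|\partial_y^l\chi|&\leq(1+|y|)(1+\omega|z|)^l\,e^{2\sqrt{\omega|yz|}}\\
&\leq(1+|y|)(1+\omega|z|)^l\,e^{\lambda|z|+\omega|y|/\lambda}.
\end{split}
\label{eqn:kernel}
\end{equation}
Take $\lambda=a_-/2$. Then $\bj_\xi$ and its $\xi$-derivatives are bounded, uniformly
in $z\leq0$, when $w$ and $\xi$ are bounded. Moreover,
$|\one_{w>\xi}\,\bj_\xi|\leq Ce^{C|\xi|}$. Termwise integration gives
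\[
\int_{-\infty}^we^{\alpha\xi}\,\bj_\xi\,d\xi=\alpha^{-2}(\eta_\alpha,q_\alpha).
\]

Put $\gamma(\xi)=\av{\one_{w>\xi}\,\bj_\xi}\in\mathbf R^2$. It vanishes for
$\xi\geq0$. Apply \eqref{eqn:Tartar} with large $\alpha,\alpha'$. By Fubini's theorem
and the uniqueness of the Laplace transform,
\begin{equation}
\gamma(\xi)\wedge\gamma(\xi')
=\av{\one_{w>\max\{\xi,\xi'\}}\;\bj_\xi\wedge\bj_{\xi'}}
\label{eqn:kinetic}
\end{equation}
for almost all $(\xi,\xi')$. Both sides are continuous when $\xi$ and $\xi'$ are
approached from above. So \eqref{eqn:kinetic} holds everywhere.

Since $a_+-a_-=1$,
\begin{equation}
\bj_\xi\wedge\bj_{\xi'}=(1-\kappa)(\xi'-\xi)\,\sigma\,K(w-\xi,w-\xi',z),
\label{eqn:wedge}
\end{equation}
where
\[
K(y,y',z)=\frac{\chi(y,z)\chi_y(y',z)-\chi_y(y,z)\chi(y',z)}{y-y'}.
\]
The function $K$ is smooth and symmetric in $(y,y')$, and $K(0,0,z)=1$. By
\eqref{eqn:kernel}, the products of $\sigma=e^{a(w+z)}$ with $K$ and with its
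derivatives in $y,y'$ are bounded for bounded $y,y'$, uniformly in $w,z\leq0$.

\medskip
\noindent{\it Step 2. If $\gamma(\xi)\wedge\gamma(\xi')$ is smooth on
$\Xi\times\Xi$ for an open interval $\Xi$, then $\nu\{w\in\Xi\}=0$.}

The function $\gamma(\xi)\wedge\gamma(\xi')$ is antisymmetric. So its quotient by
$(1-\kappa)(\xi'-\xi)$ extends to a smooth symmetric function $\Gamma$ on
$\Xi\times\Xi$. By \eqref{eqn:kinetic} and \eqref{eqn:wedge},
\[
\Gamma(\xi,\xi')=\av{\one_{w>\max\{\xi,\xi'\}}\,\sigma K(w-\xi,w-\xi',z)}.
\]
Letting $\xi'\downarrow\xi$ shows that this also holds on the diagonal.

Let $[\xi_-,\xi_+]\subset\Xi$, $\xi\in[\xi_-,\xi_+]$ and $y=w-\xi$, and let
$\varepsilon>0$ be small. Then
\begin{align*}
\Gamma(\xi,\xi)-\Gamma(\xi-\varepsilon,\xi+\varepsilon)
={}&\av{\one_{\xi<w\leq\xi+\varepsilon}\,\sigma K(y,y,z)}\\
&+\av{\one_{w>\xi+\varepsilon}\,
\sigma\{K(y,y,z)-K(y+\varepsilon,y-\varepsilon,z)\}}.
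\end{align*}
By the symmetry of $\Gamma$ and $K$, the left side and the last term are
$O(\varepsilon^2)$, uniformly in $\xi$. In the remaining term,
$\sigma K(y,y,z)=\sigma+O(\varepsilon)$. Hence
\[
\av{\one_{\xi<w\leq\xi+\varepsilon}\,\sigma}
\leq C\varepsilon^2+C\varepsilon\,\nu\{\xi<w\leq\xi+\varepsilon\}.
\]
Sum over a partition of $(\xi_-,\xi_+]$ into intervals of length $\varepsilon$, and
let $\varepsilon\to0$. We get $\av{\one_{\xi_-<w\leq\xi_+}\sigma}=0$. Since $\sigma>0$,
the claim follows.

\medskip
\noindent{\it Step 3. Conclusion.}
Let $\xi_*\in[-\infty,0]$ be the infimum of those $\xi$ for which the vectors
$\gamma(\xi')$, $\xi'>\xi$, do not span $\mathbf R^2$. On $(\xi_*,\infty)^2$ we have
$\gamma(\xi)\wedge\gamma(\xi')=0$. By Step 2, $\nu\{w>\xi_*\}=0$.

If $\xi_0<\xi_*$, there are $\xi_1,\xi_2>\xi_0$ such that $\gamma(\xi_1)$ and
$\gamma(\xi_2)$ are linearly independent. For $\xi<\xi_0$ and $n=1,2$,
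\eqref{eqn:kinetic} gives
\[
\gamma(\xi)\wedge\gamma(\xi_n)=\av{\one_{w>\xi_n}\,\bj_\xi\wedge\bj_{\xi_n}}.
\]
The right side is smooth in $\xi$. Hence $\gamma$ is smooth on $(-\infty,\xi_0)$, and
Step 2 gives $\nu\{w<\xi_0\}=0$. Therefore $\nu$ is zero or is carried by the line
$w=\xi_*$.

From \eqref{eqn:pairs} we have
$(q_\beta,\eta_\beta)(z,w)=\alpha^{-1}\sqrt\omega\,(\eta_\alpha,q_\alpha)(w,z)$. So the
relations \eqref{eqn:Tartar} are invariant under the exchange of $w$ and $z$, and $z$
is also constant $\nu$-almost everywhere. Thus $\nu$ is a Dirac mass multiplied by
some $\mu\in[0,1]$. Finally,
\[
\eta_\alpha q_{\alpha'}-\eta_{\alpha'}q_\alpha
=(1-\kappa)(\alpha'-\alpha)\,\sigma\,e^{(\alpha+\alpha')w+(\beta+\beta')z}\neq0
\qquad(\alpha\neq\alpha').
\]
Hence \eqref{eqn:Tartar} gives $\mu=\mu^2$. This proves Proposition \ref{pro:Young}.
\qed

\end{document}
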